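\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{introtheo}{Theorem}[section]
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{deftn}[theo]{Definition}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\LL{\mathbb{L}}
\def\Gm{\mathbb{G}_m}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\fS{\mathfrak{S}}
\def\fM{\mathfrak{M}}
\def\fN{\mathfrak{N}}
\def\fL{\mathfrak{L}}
\def\fB{\mathfrak{B}}
\def\fZ{\mathfrak{Z}}
\def\fP{\mathfrak{P}}
\def\fm{\mathfrak{m}}
\def\Fil{\mathrm{Fil}}
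\def\gr{\mathrm{gr}}
\def\Br{\mathrm{Br}}
\def\sat{\mathrm{sat}}
\def\cris{\mathrm{cris}}
\def\et{\text{\rm\'et}}
\def\dlog{\operatorname{dlog}}
\def\Ac{A_{\mathrm{cris}}}
\def\Acn{A_{\mathrm{cris},n}}
\def\As{\hat A_{\mathrm{st}}}
\def\Asn{\hat A_{\mathrm{st},n}}
\def\Tst{T_{\mathrm{st}\star}}
\def\br#1{\langle #1\rangle}

\title{Torsion crystalline and \'etale cohomology\\ in arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a proper semi-stable scheme over the ring of integers of a $p$-adic field $K$ of absolute ramification index $e$. Caruso recovered the \'etale cohomology of $X_{\bar K}$ modulo $p^n$ from the log-crystalline cohomology of $X$ modulo $p^n$, in degrees $i<r$, under the assumption $er<p-1$. We remove the restriction on the ramification: the period isomorphism holds for all $e$, all $n$ and all $i\leq r\leq p-2$. In this range the log-crystalline cohomology need not be a Breuil module, but we show that it has a canonical subquotient which is one, with the same Galois representation. The range is optimal. For every $K$, every $n$ and every $i\geq p-1$, we construct two smooth projective schemes with isomorphic crystalline cohomology modulo $p^n$ in degree $i$, all structures included, whose \'etale cohomology groups have different orders.
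\end{abstract}

\tableofcontents

\section{Introduction}

We fix a prime $p$ and a perfect field $k$ of characteristic $p$, and we put $W=W(k)$. Let $K$ be a totally ramified extension of $W[1/p]$ of degree $e$, with ring of integers $\O_K$. We choose a uniformizer $\pi$, with Eisenstein polynomial $E=E(u)$, and an algebraic closure $\bar K$, with Galois group $G_K$. Let $S$ be the $p$-adically completed divided power envelope of $W[u]\to\O_K$, $u\mapsto\pi$. An index $n$ on a ring or a scheme denotes reduction modulo $p^n$.

\medskip

Let $X$ be a proper semi-stable scheme over $\O_K$. Our purpose is to find exactly in which degrees the torsion \'etale cohomology of $X_{\bar K}$ can be read off from the torsion log-crystalline cohomology of $X$. By $H^i_{\text{log-cris}}(X_n/S_n)$ we mean the $S_n$-module $M=M^0$ together with the modules
$$M^t=H^i((X_n/S_n)_\cris,\J^{[t]}),$$
the natural maps $\iota:M^t\to M^{t-1}$, the products $\Fil^aS\otimes M^t\to M^{a+t}$, the divided Frobenius maps $\phi_t:M^t\to M$ for $t\leq p-1$, and the monodromy $N$. The main result is the following.

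\begin{introtheo}
\label{th:comp}
Let $n\geq1$ and $0\leq i\leq r\leq p-2$. Whatever the value of $e$, there is a canonical isomorphism of Galois modules
$$H^i_\et(X_{\bar K},\Z/p^n\Z)(r)\simeq\Tst\big(H^i_{\text{\rm log-cris}}(X_n/S_n)\big).$$
\end{introtheo}

\noindent
Here $\Tst$ is given by Breuil's formula $\Tst(M)=\Fil^r(\As\otimes_SM)^{\phi_r=1}_{N=0}$. Definition \ref{def:tst} says how to read it when the maps $\iota$ are not injective.

\medskip

For $e=1$, such an isomorphism is due to Fontaine--Messing \cite{FM} and Kato in the case of good reduction, and to Breuil \cite{Br98} in the semi-stable case. Caruso \cite[Theorem 1.1]{Ca08} proved it for $er<p-1$ and $i<r$ (and for $i=r$ if $n=1$), and deduced Serre's conjecture on tame inertia. For smooth $X$, Li and Liu \cite{LL1} reached $ei<p-1$ for all $n$. They also treated $i\leq p-2$ under the hypothesis that prismatic cohomology modulo $p^n$ has no $u$-torsion in degrees $i$ and $i+1$. A relative version, again in small ramification, is announced in \cite{DW}.

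In the ramified case, these results rest on showing that $M$ is a Breuil module. Breuil asked whether this kind of structure persists for all $e$ \cite[Question 4.1]{Br02}, and Li and Liu \cite{LL1,LL2} showed that it does not, already for $i=1$ and $e=p-1$. Theorem \ref{th:comp} says that the period isomorphism survives this failure. We also find what replaces the Breuil module. For a submodule $L\subset M$, let $\gamma(L)$ be the submodule generated by the $\phi_r(x)$ with $x\in M^r$ and $\iota(x)\in L$. Put
$$\Br(M)=\bigcap_{m\geq0}\gamma^m(M)\Big/\bigcup_{m\geq0}\gamma^m(0).$$

\begin{introtheo}
\label{th:breuil}
Under the hypotheses of Theorem \ref{th:comp}, let $M=H^i_{\text{\rm log-cris}}(X_n/S_n)$. Then $\Br(M)$, with the induced $\Fil^r$, $\phi_r$ and $N$, is a torsion Breuil module, and
$$H^i_\et(X_{\bar K},\Z/p^n\Z)(r)\simeq\Tst(\Br(M)).$$
If $er<p-1$, then $\Br(M)=M$, and $M$ is an object of the category $\underline{\mathcal M}^r$ of \cite{Ca08}.
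\end{introtheo}

\noindent
The last assertion includes the case $i=r$, $n>1$, which was left open in \cite[\S4.2]{Ca08}.

\medskip

One would like to remove the bound on the degree as well, if necessary by changing the functor. It is known that the usual functors behave badly in weight $p-1$; see \cite[Theorem 1.9]{LL2} and \cite{TVX}. We prove that no functor at all can work, over any base.

\begin{introtheo}
\label{th:sharp}
Let $n\geq1$ and $i\geq p-1$. There are smooth projective schemes $X$ and $X'$ over $\Z_p$, of relative dimension $i+1$ and not necessarily connected, such that for every $K$:
\begin{enumerate}
\item[i)] $H^i_{\text{\rm log-cris}}((X_{\O_K})_n/S_n)$ and $H^i_{\text{\rm log-cris}}((X'_{\O_K})_n/S_n)$ are isomorphic, with all the structures listed above;
\item[ii)] $H^i_\et(X_{\bar K},\Z/p^n\Z)$ and $H^i_\et(X'_{\bar K},\Z/p^n\Z)$ have different orders.
\end{enumerate}
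\end{introtheo}

\noindent
Thus, for given $K$ and $n$, log-crystalline cohomology modulo $p^n$ in degree $i$ determines \'etale cohomology modulo $p^n$ in degree $i$ if and only if $i\leq p-2$.

\bigskip

The paper is organized as follows. Section \ref{sec:alg} contains the linear algebra. Its main point is the behaviour of $\gamma$ on kernels and images. In Section \ref{sec:cris} we show that log-crystalline cohomology is computed by a finite complex whose terms of degree $\leq r$ are Breuil modules without monodromy, and we deduce the structure of $\Br(M)$. In Section \ref{sec:et} we combine this with the theorem of Kato and Tsuji on nearby cycles, following the outline of \cite{Br98} and \cite{Ca08}, to prove Theorems \ref{th:comp} and \ref{th:breuil}. Section \ref{sec:sharp} proves Theorem \ref{th:sharp}, starting from a quotient of a Fermat hypersurface.

In Sections \ref{sec:alg} to \ref{sec:et} we take $p$ odd and fix $0\leq r\leq p-2$. For $p=2$ the first two theorems concern only $i=r=0$. Then $M=S_n\otimes_WW(k')$, where $k'$ is the \'etale $k$-algebra $H^0(X_k,\O)$, and they are immediate.

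\section{The objects of linear algebra}
\label{sec:alg}

\subsection{The rings}

We use the conventions of \cite[\S2]{Ca08}. The ring $S$ is local, with maximal ideal $\fm_S$. It carries the divided power filtration, a Frobenius with $\phi(u)=u^p$, and a derivation with $N(u)=-u$. Divided power filtrations are extended by $\Fil^t=\Fil^0$ for $t<0$. For every integer $t\leq p-1$ we have $\phi_t=p^{-t}\phi:\Fil^tS\to S$, and $c=\phi_1(E)$ is a unit.

Put $\fS=W[[u]]$ and $\fm=(p,u)\subset\fS$. The Frobenius of $\fS$ is finite free. We have $S/\Fil^tS=\fS/E^t$ for $0\leq t\leq p$, and $S_1$ is free over $k[u]/u^{ep}$.

Let $\O^\flat=\varprojlim\O_{\bar K}/p$. We choose a system $\underline\pi$ of $p$-power roots of $\pi$ and make $W(\O^\flat)$ a flat $\fS$-algebra by $u\mapsto[\underline\pi]$. Then $\Acn=W_n(\O^\flat)\otimes_\fS S$. It is flat over $S_n$, and $\Fil^t\Acn=\Fil^tS\cdot\Acn$. The ring $\Asn$ is the divided power polynomial algebra $\Acn\br\xi$. It is an $S$-algebra through $u\mapsto[\underline\pi]/(1+\xi)$. It has a filtration, a Frobenius, an $S$-linear action of $G_K$, and an $\Ac$-linear derivation with $N(\xi)=1+\xi$. We write $\epsilon:\Asn\to\Acn$ for the morphism of $S$-algebras which kills the $\xi^{[j]}$, $j\geq1$.

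For a filtered module $F$, let $R(F)=\bigoplus_{t\in\Z}\Fil^tF$ be its Rees module. We write $z$ for the element $1$ of $R(S_n)$ placed in degree $-1$, so that $R(F)/z=\gr\,F$.

\begin{lemma}
\label{lem:ast}
\begin{enumerate}
\item[i)] $\Asn$ is flat over $S_n$, and $R(\Asn)$ is flat over $R(S_n)$.
\item[ii)] Let $M$ be an $S_n$-module with an operator $N$ satisfying the Leibniz rule. Then $\epsilon:(\As\otimes_SM)_{N=0}\to\Ac\otimes_SM$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F^m$ be the ideal spanned by the $\xi^{[j]}$, $j\geq m$. Each $F^m/F^{m+1}$ is isomorphic to the $S_n$-module $\Acn$. Since $\xi$ is nilpotent, the image of $S_n$ lies in the subring generated by $\Acn$ and $\xi$. As $\xi\xi^{[j]}=(j+1)\xi^{[j+1]}$, the blocks $\bigoplus_{lp^n\leq j<(l+1)p^n}\Acn\xi^{[j]}$ are $S_n$-submodules. Their direct sum is $\Asn$, and each is a finite extension of copies of $\Acn$. Hence $\Asn$ is flat, and the $F^m\otimes M$ form a separated filtration of $\As\otimes M$ with graded pieces $\Ac\otimes M$. For $m\geq1$, $N$ maps the $m$-th piece isomorphically onto the $(m-1)$-th. This gives ii).

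The element $z$ is a non-zero-divisor on both Rees rings, so flatness can be checked after inverting $z$ and modulo $z$. The first case has just been seen. In the second, $\gr\,\Asn=(\O_{\bar K}/p^n)\br{E,\xi}$ is flat over $\gr\,S_n=(\O_K/p^n)\br E$.
\end{proof}

\subsection{Breuil modules and Kisin modules}

A \emph{triple} is an $S$-module $M$, an $S$-module $M^r$ with a linear map $\iota:M^r\to M$, and a $\phi$-semi-linear map $\phi_r:M^r\to M$. Both modules are assumed to be killed by a power of $p$. Triples form an abelian category. When $\iota$ is injective we write $\Fil^rM$ for $M^r$.

\begin{deftn}
For a triple $M$ and a submodule $L\subset M$, put $\gamma(L)=S\cdot\phi_r(\iota^{-1}L)$. Put $M^+=\bigcap_m\gamma^m(M)$ and $M^-=\bigcup_m\gamma^m(0)$, viewed as subtriples by means of $\iota^{-1}(M^\pm)$. Then $M^-\subset M^+$, and $\Br(M)$ is the triple $M^+/M^-$. Its map $\iota$ is injective.
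\end{deftn}

For objects killed by $p$, the passage to $M^+$ is essentially the functor Gen of \cite[\S3]{Ca11}, where a quotient construction of the same kind is also studied. The operator $\gamma$ preserves inclusions, and $g(\gamma L)\subset\gamma(gL)$ for every morphism $g$.

\medskip

A \emph{quasi-Breuil module} is an object of the category $\mathrm{Mod}^{r,\phi}_{/S_\infty}$ of \cite{CL}. Thus $\iota$ is injective, $\Fil^rS\cdot M\subset\Fil^rM$, $\phi_r(sx)=c^{-r}\phi_r(s)\phi_r(E^rx)$ for $s\in\Fil^rS$, and $M$ is a successive extension of such triples which are finite free over $S_1$ and generated by the image of $\phi_r$. A \emph{Breuil module} is a quasi-Breuil module with a $W$-linear operator $N$ satisfying the Leibniz rule, $EN(\Fil^rM)\subset\Fil^rM$ and $\phi_r\circ EN=cN\circ\phi_r$.

A \emph{Kisin module} is a finite $\fS$-module $\fM$, killed by a power of $p$ and without $u$-torsion, with a linear map $1\otimes\phi:\phi^*\fM\to\fM$ whose cokernel is killed by $E^r$. This map is injective. We shall rather use
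$$\psi=E^r(1\otimes\phi)^{-1}:\fM\to\phi^*\fM,$$
which is injective, with image containing $E^r\phi^*\fM$. One attaches to $\fM$ the triple $\cM(\fM)=S\otimes_{\phi,\fS}\fM$, in which
$$\Fil^r\cM(\fM)=\psi(\fM)+\Fil^pS\cdot\cM(\fM),\qquad\phi_r(\psi x)=c^r\otimes x .$$
Here $\psi x$ also denotes the image of $\psi x$ in $\cM(\fM)$. The next result holds for every $e$.

\begin{theo}[Caruso--Liu, {\cite[Proposition 2.1.2 and Theorem 2.3.1]{CL}}]
\label{th:CL}
The functor $\cM$ is an equivalence from Kisin modules to quasi-Breuil modules. It takes short exact sequences of Kisin modules to short exact sequences of triples.
\end{theo}

For a submodule $\fL\subset\fM$, let $\br\fL\subset\cM(\fM)$ be the submodule generated by $1\otimes\fL$, and put $\theta\fL=\psi^{-1}(\phi^*\fL)$. The formula for $\phi_r$ gives
\begin{equation}
\label{eq:theta}
\br{\theta\fL}\subset\gamma\br\fL .
\end{equation}
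Write $(\fL:\fm^j)=\{x\in\fM:\fm^jx\subset\fL\}$. Since $\phi$ is flat and $\phi(\fm^j)\subset\fm^j$, we have
\begin{equation}
\label{eq:colon}
(\phi^*\fL:\fm^j)\subset\phi^*(\fL:\fm^j).
\end{equation}

We call $\fL$ \emph{stable} if $\fL\subset\theta\fL$, and \emph{saturated} if $\fM/\fL$ has no $u$-torsion. If $\fL$ is stable, so is $\fL^\sat=\fM\cap\fL[1/u]$. If $\fL$ is stable and saturated, then $\fL$ and $\fM/\fL$ are Kisin modules, because $\psi:\fL[1/u]\to\phi^*\fL[1/u]$ is bijective for reasons of length. By Theorem \ref{th:CL}, $\br\fL$ with the induced filtration is then $\cM(\fL)$, and $\gamma\br\fL=\br\fL$. This applies to kernels of morphisms, and in particular to the $\fM[p^j]$. The graded pieces of the filtration $(\fM[p^j])_j$ are Kisin modules killed by $p$.

\subsection{Kernels and images}

When $er\geq p-1$, the kernel and the image of a morphism of quasi-Breuil modules need not be quasi-Breuil. We show that iterating $\gamma$ repairs them in finitely many steps. For kernels we allow a more general target, which is what gives access to the degree $i=r$.

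\begin{prop}
\label{prop:ker}
Let $Q$ be a triple which is finite free over $S_n$, with $\iota$ injective and $E^rQ\subset\Fil^rQ$. Let $f:\cM(\fM)\to Q$ be a morphism with kernel $Z$, and let $\fZ\subset\fM$ be the largest stable submodule such that $\br\fZ\subset Z$.
\begin{enumerate}
\item[i)] $\fZ$ is saturated.
\item[ii)] $\gamma^m(Z)=\br\fZ$ for all large $m$.
\item[iii)] Assume that $er<p-1$ and that
\begin{equation}
\label{eq:star}
\phi_r\big((\Fil^rQ)[p]\big)\cap\fm_S\cdot Q[p]\subset u^p\cdot Q[p].
\end{equation}
Then $Z=\br\fZ$.
\end{enumerate}
\end{prop}

\begin{proof}
i) By (\ref{eq:colon}), $\fZ'=(\fZ:\fm)$ is stable. For $x\in\fZ'$, the element $y=f(\psi x)$ is killed by $p$ and $u$. It therefore lies in $p^{n-1}u^{ep-1}Q$, which is contained in $p^{n-1}E^{r+1}Q$ because $ep-1\geq e(r+1)$. As $\phi(E)=pc$, we get $c^rf(1\otimes x)=\phi_r(y)=0$. By maximality $\fZ'=\fZ$, so $\fZ$ is saturated.

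\medskip

We now make two reductions for ii) and iii). We have $\br\fZ\subset\gamma(Z)\subset Z$, and $\gamma\br\fZ=\br\fZ$. Replacing $\fM$ by $\fM/\fZ$, we may assume $\fZ=0$. We must then show that $\gamma^m(Z)=0$ for large $m$, and in case iii) that $Z=0$.

Suppose $p^{j+1}\fM=0$ with $j\geq1$, and put $\fM''=\fM/\fM[p^j]$. Multiplication by $p^j$ gives an injective morphism $g:\fM''\to\fM$. The morphism $f\circ\cM(g)$ again has $\fZ=0$, and its kernel contains the image of $Z$. If the result is known for $\fM''$, then $\gamma^m(Z)$ for large $m$ (or $Z$, in case iii) lies in $\cM(\fM[p^j])$. By induction on $j$ we may therefore assume $p\fM=0$.

\medskip

ii) Put $\cM=\cM(\fM)$. Now $\phi_r$ kills $\Fil^pS\cdot\cM$, and $\cM/\Fil^pS\cdot\cM=\phi^*(\fM/u^e\fM)$. Hence for any submodule $L$,
$$\gamma(L)=\big\langle\{x\in\fM:\psi x\in L+\Fil^pS\cdot\cM\}\big\rangle .$$
Moreover $\br{u^e\fM}=0$. On submodules containing $u^e\fM$, the map $\fL\mapsto\br\fL$ reflects inclusions, and $\gamma\br\fL=\br{\theta\fL}$. Since $\fM/u^e\fM$ has finite length, the decreasing sequence $\gamma^m(Z)$ stops at some $\br{\fL_0}$, with $\fL_0=\theta\fL_0+u^e\fM$.

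Put $\fL_m=\theta^m\fL_0$. This sequence decreases. For $a\geq e$ we have $pa-er\geq a+1$ and $u^{pa}\phi^*\fM\subset\psi(u^{pa-er}\fM)$, so that for every $\fL$
$$\theta(\fL+u^a\fM)\subset\theta\fL+u^{a+1}\fM .$$
By induction $\fL_m\subset\fL_{m+1}+u^{e+m}\fM$. As $\fM$ is complete, $\fL_0=\fL_\infty+u^e\fM$ with $\fL_\infty=\bigcap\fL_m$. The module $\fL_\infty$ is stable, because $\phi^*$ commutes with intersections, and $\br{\fL_\infty}\subset Z$. So $\fL_\infty=0$ and $\br{\fL_0}=0$.

\medskip

iii) The map $f:\cM\to Q[p]$ goes between free $S_1$-modules. Suppose that it is not injective. Then it is not injective modulo $\fm_S$, and there is $x\in\fM\setminus u\fM$ with $f(1\otimes x)\in\fm_S\cdot Q[p]$. For $a\geq1$ put
$$\fL(a)=\{x\in\fM:f(1\otimes x)\in u^{pa}\cdot Q[p]\}.$$
By (\ref{eq:star}), $x\in\fL(1)$, so $\fL(1)$ contains a saturated submodule of rank one. This property is preserved by $\theta$.

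If $x'\in\theta\fL(a)$, then $f(\psi x')\in u^{pa-er}E^r\cdot Q[p]$, and $pa-er\geq a+1$ because $er<p-1$. Applying $\phi_r$ gives $\theta\fL(a)\subset\fL(a+1)$. The $\theta^m\fL(1)$ thus form a decreasing sequence, none of whose terms lies in $u\fM$. By Chevalley's lemma their intersection is non-zero. It is stable, and it lies in $\fL(e)$, which is killed by $f$. This contradicts $\fZ=0$.
\end{proof}

The next proposition exploits an extra divisibility of $\psi$ by $E$. Li and Liu use a similar divisibility for the torsion of prismatic cohomology \cite[Remark 1.5]{LL2}.

\begin{prop}
\label{prop:im}
Let $d:\fN\to\fM$ be a morphism of Kisin modules, with image $\fB$.
\begin{enumerate}
\item[i)] If $\psi(\fN)\subset E\phi^*\fN$, then $\gamma^m\br\fB=\br{\fB^\sat}$ for all large $m$.
\item[ii)] If $er<p-1$, then $\fB$ is saturated.
\end{enumerate}
\end{prop}

\begin{proof}
i) We have $\gamma^m\br\fB\subset\gamma^m\br{\fB^\sat}=\br{\fB^\sat}$. For the converse, let $x\in\fM$ satisfy $Ex=dy$. Then $E\psi x=(\phi^*d)(\psi y)\in E\phi^*\fB$. Since $E$ is a non-zero-divisor on $\phi^*\fM$, we get $\psi x\in\phi^*\fB$.

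Put $\fB_m=(\fB:\fm^m)$. If $x\in\fB_m$ with $m\geq1$, the above applies to every element of $\fm^{m-1}x$. So $\fm^{m-1}\psi x\subset\phi^*\fB$, and (\ref{eq:colon}) gives $\fB_m\subset\theta\fB_{m-1}$. By (\ref{eq:theta}), $\br{\fB_m}\subset\gamma^m\br\fB$. Finally $\fB_m=\fB^\sat$ for large $m$.

ii) This is well known. We must show that an inclusion $\fB\subset\fB'$ of Kisin modules with quotient of finite length is an equality. Filtering by the kernels of the $p^j$, we may assume $p\fB'=0$. Let $a$ be minimal with $u^a\fB'\subset\fB$. Then $u^{a+er}\phi^*\fB'\subset\psi(u^a\fB')\subset\phi^*\fB$. Hence $pa\leq a+er$, and $a=0$.
\end{proof}

\subsection{Functors to Galois representations}

For a triple $M$, let $T(M)$ and $T^1(M)$ be the kernel and the cokernel of
$$\phi\otimes\phi_r-1\otimes\iota:\Ac\otimes_SM^r\longrightarrow\Ac\otimes_SM .$$
The kernel is the functor $T_S$ of \cite{LL1}. By flatness, a short exact sequence of triples gives a six-term exact sequence in $T$ and $T^1$. The following lemma is essentially known (compare \cite[\S6]{LL1}).

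\begin{lemma}
\label{lem:T}
\begin{enumerate}
\item[i)] $T^1$ vanishes on quasi-Breuil modules, hence on all their quotient triples.
\item[ii)] If a morphism of Kisin modules $\fN\to\fM$ has cokernel of finite length, then $T(\cM(\fN))\to T(\cM(\fM))$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fM$ be killed by $p$, of rank $d$ over $k[[u]]$. Put $\fM^\flat=\O^\flat\otimes\fM$, and choose $\tilde c\in k[[u]]^\times$ with the same image as $c$ in $S_1/\Fil^pS_1$. Consider the complex
\begin{equation}
\label{eq:flat}
\fM^\flat\longrightarrow\phi^*\fM^\flat,\qquad x\longmapsto\tilde c^r\otimes x-\psi x .
\end{equation}
Its subcomplex $\psi^{-1}(u^{ep}\phi^*\fM^\flat)\to u^{ep}\phi^*\fM^\flat$ is acyclic. Indeed $\psi$ is bijective there, and if $\psi x$ is divisible by $u^a$ with $a\geq ep$, then $1\otimes x$ is divisible by $u^{p(a-er)}$, hence by $u^{a+1}$.

In the complex defining $T(\cM(\fM))$, the two copies of $\Fil^pS\cdot(\Ac\otimes\cM(\fM))$ also form an acyclic subcomplex, as $\phi_r$ vanishes on it. The two quotient complexes coincide. So (\ref{eq:flat}) computes $T$ and $T^1$, functorially in $\fM$.

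In a basis, a fibre of (\ref{eq:flat}) is given by equations $\tilde c^rx_a^p-\sum_b\Psi_{ab}x_b=y_a$ with $\det\Psi\neq0$. They define a finite free $\O^\flat$-algebra of rank $p^d$, which is \'etale over the algebraically closed field $\mathrm{Frac}\,\O^\flat$. Hence (\ref{eq:flat}) is surjective, with kernel of order $p^d$. This proves i), by d\'evissage. It also shows that an inclusion of Kisin modules killed by $p$ and of the same rank induces a bijection on $T$.

By i), $T\circ\cM$ preserves short exact sequences. For ii) we may therefore replace $\fN$ by its image, and then filter by the kernels of the $p^j$. This reduces us to the case just treated.
\end{proof}

We now define $\Tst$. Consider $S_n$-modules $M^t$ for $0\leq t\leq r$, with $M=M^0$. Suppose given maps $\iota:M^t\to M$, products $\Fil^aS\otimes M^t\to M^{a+t}$ compatible with $\iota$, additive maps $\phi_t:M^t\to M$ with $\phi_{a+t}(sx)=\phi_a(s)\phi_t(x)$, and an operator $N$ on $M$ satisfying the Leibniz rule. Log-crystalline cohomology provides such data. So does a Breuil module, with
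$$M^t=\{x\in M:E^{r-t}x\in\Fil^rM\},\qquad\phi_t(x)=c^{t-r}\phi_r(E^{r-t}x).$$

\begin{deftn}
\label{def:tst}
$\Tst(M)$ is the set of $y\in(\As\otimes_SM)_{N=0}$ for which there are finitely many $a_j\in\Fil^{t_j}\Asn$ and $x_j\in M^{r-t_j}$, with $0\leq t_j\leq r$, such that
\begin{equation}
\label{eq:witness}
y=\sum_ja_j\otimes\iota(x_j)=\sum_j\phi_{t_j}(a_j)\otimes\phi_{r-t_j}(x_j).
\end{equation}
\end{deftn}

This is a $G_K$-stable subgroup. For a Breuil module it is the usual $\Fil^r(\As\otimes_SM)^{\phi_r=1}_{N=0}$ of \cite{Br98} and \cite[\S2.3.3]{Ca08}.

\begin{lemma}
\label{lem:tstT}
The map $\epsilon$ sends $\Tst(M)$ injectively into $\iota(T(M))\subset\Ac\otimes_SM$.
\end{lemma}

\begin{proof}
Injectivity is Lemma \ref{lem:ast}. In (\ref{eq:witness}), write $\epsilon(a_j)=\sum_lb_{jl}s_{jl}$ with $b_{jl}\in\Acn$ and $s_{jl}\in\Fil^{t_j}S$. Then $x=\sum b_{jl}\otimes s_{jl}x_j\in\Ac\otimes M^r$ satisfies $\iota(x)=\epsilon(y)=\phi_r(x)$.
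\end{proof}

\section{Computation of the crystalline cohomology}
\label{sec:cris}

We give $X$ the log structure defined by its special fibre, and $S$ the one defined by $u$. We write $\omega^j$ for relative logarithmic differentials. The log scheme $X$ is log smooth over $\O_K$, and its reduction is of Cartier type.

\subsection{The filtered de Rham complex}
\label{subsec:dR}

We recall a standard construction \cite[\S\S3--6]{Ka89}. Cover the formal completion of $X$ by finitely many affine opens $U_\alpha$. Choose log smooth liftings $Y_\alpha$ over $S$, with liftings of Frobenius. For $\alpha_0<\dots<\alpha_m$, form the divided power envelope of $\bigcap U_{\alpha_l}$ in $\prod Y_{\alpha_l}$, and its filtered de Rham complex. Let $\cC$ be the total complex of the resulting \v Cech double complex, reduced modulo $p^n$.

The complex $\cC$ is bounded, and $\Fil^t\cC$ computes the cohomology of $\J^{[t]}$. For $t\leq p-1$ there are maps of complexes $\phi_t:\Fil^t\cC\to\cC$, obtained by reducing $p^{-t}\phi$. They satisfy $\phi_{a+t}(sx)=\phi_a(s)\phi_t(x)$ whenever $a$, $t$ and $a+t$ are at most $p-1$.

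\'Etale locally, each envelope is a divided power polynomial algebra over $Y_{\alpha_0}$. Hence the terms of $R(\cC)$ are flat over $R(S_n)$, and the construction commutes with base change. More precisely, let $A$ be one of $k$, $\Acn$, $\Asn$, with $\Fil^1k=0$. The analogous complex $\cC_A$, for the base change of $X$ to $A/\Fil^1A$, satisfies
\begin{equation}
\label{eq:bc}
R(\cC_A)=R(A)\otimes_{R(S_n)}R(\cC).
\end{equation}
The complex $\cC_k$ computes the log de Rham cohomology of $X_k$ with its Hodge filtration.

The next lemma is the isomorphism of Deligne--Illusie type of \cite[\S4.1]{Ca08}, in derived form.

\begin{lemma}
\label{lem:cartier}
\begin{enumerate}
\item[i)] $\gr\,\cC$ is a perfect complex of graded $\gr\,S_n$-modules, and $\cC$ is a perfect complex of $S_n$-modules.
\item[ii)] The map $k\otimes_{\phi,\O_K/p}\gr^r(\cC/p)\to\cC_k$ induced by $\phi_r$ is bijective on $H^j$ for $j\leq r$ and injective on $H^{r+1}$.
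\end{enumerate}
\end{lemma}

\begin{proof}
The underlying filtered complex of sheaves is locally quasi-isomorphic to $\omega^\bullet_{Y_n}$ for a single lifting $Y$, with $\Fil^t\omega^j=\Fil^{t-j}S\cdot\omega^j$. The graded differential is zero. The cohomology sheaves of the graded complex are therefore the $\gr\,S_n\otimes_{\O_K/p^n}\omega^j_{X_n}$, with grading shifted by $j$. As $X$ is proper and flat, $\gr\,\cC$ is perfect.

The Frobenius of $S_1$ factors through $\O_K/p$. By the Cartier isomorphism \cite[Theorem 4.12]{Ka89}, the cohomology sheaves of $\cC/p$ are the $S_1\otimes_{\phi,\O_K/p}\omega^j_{X_1}$. So $\cC/p$ is perfect. Since $p$ is nilpotent, so is $\cC$.

Modulo $p$, the map $\phi_r$ kills $\Fil^{r+1}$. Locally it sends $E^{r-j}\omega$, for a $j$-form $\omega$, to $c^{r-j}\phi_j(\omega)$, and $\phi_j$ induces the inverse Cartier operator. Hence the cone of $S_1\otimes_\phi\gr^r(\cC/p)\to\cC/p$ is the hypercohomology of a complex whose cohomology sheaves are flat over $S_1$ and lie in degrees $>r$. Its derived base change to $k$ has cohomology in degrees $>r$ only.
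\end{proof}

\subsection{A finite model}

A filtered $S_n$-module is \emph{filtered free} if it has a finite basis $(e_a)$ with $\Fil^t=\bigoplus\Fil^{t-w_a}S_n\cdot e_a$. The integers $w_a$ are its \emph{weights}. The use of filtered free complexes in this setting goes back to Faltings \cite{Fa99}.

\begin{prop}
\label{prop:model}
There is a bounded complex $P$ of filtered free $S_n$-modules, and a filtered map $\lambda:P\to\cC$, such that $\Fil^t\lambda$ is a quasi-isomorphism for $t\leq r+1$ and the weights of $P^j$ lie in $[0,\min(j,r+1)]$.
\end{prop}

\begin{proof}
Put $s=r+1$ and $R=R(S_n)$. The graded ring $R$ has a unique maximal homogeneous ideal, with quotient $k$. So perfect complexes of graded $R$-modules are represented by bounded complexes of finite graded free modules, that is, by Rees modules of filtered free complexes.

Choose a quasi-isomorphism $P'\to\cC$ with $P'$ bounded and finite free, and give $P'$ the weight $0$. Let $C$ be the cone of $R(P')\to R(\cC)$. Its graded components of degree $t\leq0$ are acyclic. By Lemma \ref{lem:cartier}, the cone of $z$ on $C$ is perfect over $R/z$, hence over $R$. Therefore the fibre $C'$ of $z^s$ on $C$ is perfect, and $C'\to C$ is a quasi-isomorphism in degrees $t\leq s$. The homotopy fibre product $R(\cC)\times_CC'$ is an extension of $C'$ by $R(P')$, so it is perfect. It gives a filtered free complex $P$ and a map $\lambda:P\to\cC$ which is a quasi-isomorphism on $\Fil^t$ for all $t\leq s$.

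Replace each weight larger than $s$ by $s$. The differential and $\lambda$ remain filtered, and $\Fil^tP$ is unchanged for $t\leq s$. Next split off contractible summands, until the differential has no unit coefficient between two basis vectors of equal weight. Then $\gr(P\otimes k)$ has zero differential.

The cone of $\gr\,\lambda$ is acyclic in degrees $t<s$. Since $\gr\,S_n$ is non-negatively graded, this remains true after tensoring with $k$. So $P\otimes k\to\cC_k$ is a quasi-isomorphism on $\gr^t$ for $t<s$. It is also a quasi-isomorphism of unfiltered complexes, hence a quasi-isomorphism on $\Fil^s$. The number of basis vectors of $P^j$ of weight $w$ is thus $\dim H^{j-w}(X_k,\omega^w)$ for $w<s$, and $\dim H^j(X_k,\omega^{\geq s})$ for $w=s$. These numbers vanish unless $0\leq w\leq j$.
\end{proof}

We now put a Frobenius on $P$. It is only determined up to homotopy, and we use this freedom to make it as non-degenerate as possible in each degree.

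\begin{theo}
\label{th:model}
There is a semi-linear map of complexes $\phi_r:\Fil^rP\to P$ such that:
\begin{enumerate}
\item[i)] $\lambda$ induces isomorphisms of triples $H^j(P)\simeq H^j(\cC)$;
\item[ii)] $P^j$ is a quasi-Breuil module for $j\leq r$;
\item[iii)] $P^j$ satisfies condition (\ref{eq:star}) for $j\leq r+1$.
\end{enumerate}
\end{theo}

\begin{proof}
Write $de_a=\sum_bd_{ab}e_b$, with $d_{ab}\in\Fil^{w_a-w_b}S_n$. All weights lie in $[0,p-1]$, so we can define a complex of free modules $\tilde P$ and two maps of complexes, $\nu:\Fil^rP\to\tilde P$ semi-linear and $\Phi_0:\tilde P\to\cC$ linear, by
$$d\tilde e_a=\sum_b\phi_{w_a-w_b}(d_{ab})\tilde e_b,\qquad\nu(se_a)=\phi_{r-w_a}(s)\tilde e_a,\qquad\Phi_0(\tilde e_a)=\phi_{w_a}(\lambda e_a).$$
We have $\Phi_0\nu=\phi_r\lambda$. As $\tilde P$ is bounded and free, there is $\Phi:\tilde P\to P$ with $\lambda\Phi$ homotopic to $\Phi_0$. For any such $\Phi$, the map $\phi_r=\Phi\nu$ satisfies i).

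Since $\phi_t\equiv0\pmod p$ for $t<0$, the $\tilde e_a$ with $w_a\leq r$ span a subcomplex $V$ of $\tilde P\otimes k$. The map $\nu$ identifies $k\otimes_\phi\gr^r(P/p)$ with $V$, as $\nu(E^{r-w_a}e_a)=c^{r-w_a}\tilde e_a$. Let $F:V\to\bar P=P\otimes k$ be induced by $\Phi$. By Lemma \ref{lem:cartier}, $H^j(F)$ is bijective for $j\leq r$ and injective for $j=r+1$. Moreover $\dim V^j\leq\dim\bar P^j$, with equality for $j\leq r$ by the bound on the weights.

We claim that $\Phi$ can be changed by a homotopy so that $F^j$ is injective for all $j\leq r+1$. Suppose this has been done in degrees $<j$, where $F$ is then bijective. Let $x\in V^j$ be a cocycle with $Fx=0$. Then $x=dy$, and $Fy$ is a cocycle. So $Fy=Fy'+dFy''$ with $y'$ a cocycle. Hence $y=y'+dy''$ and $x=0$. Thus $F^j$ is injective on cocycles.

A homotopy $h:V^{j+1}\to\bar P^j$ replaces $F^j$ by $F^j+hd$ and does not affect lower degrees. Here $hd$ is an arbitrary linear map vanishing on cocycles. As $\dim V^j\leq\dim\bar P^j$, we can make $F^j$ injective. We extend $h$ to $\tilde P^{j+1}\otimes k$ and lift it to $S_n$. This proves the claim.

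For $j\leq r$ the map $\Phi^j$ is now an isomorphism, so $\phi_r(\Fil^rP^j)$ generates $P^j$. Since $P^j$ is a successive extension of copies of $P^j/p$, this gives ii).

For iii), identify $P^j[p]$ with $P^j/p$. There
$$\phi_r\Big(\sum s_ae_a\Big)=\sum_{w_a\leq r}\phi_{r-w_a}(s_a)\,\Phi(\tilde e_a),\qquad\phi_{r-w_a}(s_a)\in c^{r-w_a}k[u^p].$$
The $\Phi(\tilde e_a)$ which occur are linearly independent modulo $\fm_S$. If the sum vanishes modulo $\fm_S$, then so does each coefficient, which is therefore divisible by $u^p$.
\end{proof}

\subsection{The Breuil module}

By Theorem \ref{th:CL}, the complex $P^0\to\dots\to P^r$ is the image under $\cM$ of a complex of Kisin modules $\fP^0\to\dots\to\fP^r$.

\begin{theo}
\label{th:br}
Let $i\leq r$ and $M=H^i(\cC)$.
\begin{enumerate}
\item[i)] The sequences $\gamma^m(M)$ and $\gamma^m(0)$ are stationary, $M^+$ and $M^-$ are stable under $N$, and $\Br(M)$ is a Breuil module.
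\item[ii)] The maps $T(M)\leftarrow T(M^+)\to T(\Br(M))$ are bijective. In particular $\iota$ is injective on $T(M)$.
\item[iii)] $T^1(H^{i-1}(\cC))=0$.
\item[iv)] If $er<p-1$, then $M=\Br(M)$ as triples, and $M$ is a direct sum of modules $S_j$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $Z$ be the kernel of $P^i\to P^{i+1}$ and $B$ the image of $P^{i-1}\to P^i$, both in the category of triples. So $M=Z/B$. Let $\fZ\subset\fP^i$ be given by Proposition \ref{prop:ker}, with $Q=P^{i+1}$. Let $\fB\subset\fP^i$ be the image of $\fP^{i-1}$. Then $B=\br\fB$ as a module, and $\fB^\sat\subset\fZ$.

\medskip

i) For $B\subset L\subset Z$ we have $B\subset\gamma(B)\subset\gamma(L)$, hence $\gamma(L/B)=\gamma(L)/B$. The weights of $P^{i-1}$ are at most $r-1$, so $\Fil^rP^{i-1}\subset\Fil^1S\cdot P^{i-1}$. This means that $\psi(\fP^{i-1})\subset E\phi^*\fP^{i-1}$. Propositions \ref{prop:ker} and \ref{prop:im} now show that both sequences are stationary, and that as triples
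$$M^+=\cM(\fZ)/B,\qquad M^-=\cM(\fB^\sat)/B,\qquad\Br(M)=\cM(\fZ/\fB^\sat).$$
So $\Br(M)$ is quasi-Breuil.

The monodromy maps $M^t$ to $M^{t-1}$ and satisfies $N\phi_t=\phi_{t-1}N$. Thus $EN$ acts on $M^r$, compatibly with $\iota$, and $\phi_r\circ EN=cN\circ\phi_r$. It follows that $\gamma(L)$ is stable under $N$ whenever $L$ is. So $N$ acts on $\Br(M)$, with the required properties.

\medskip

ii) Let $x\in T(M)$. If $\iota x\in\Ac\otimes L$, then $x\in\Ac\otimes\iota^{-1}L$ by flatness, and $\iota x=\phi_rx\in\Ac\otimes\gamma(L)$. Iterating from $L=M$, we get $T(M^+)=T(M)$.

By Lemma \ref{lem:T}, the composite
\begin{equation}
\label{eq:surj}
T(P^{i-1})\longrightarrow T(B)\hookrightarrow T(\cM(\fB^\sat))
\end{equation}
is surjective, and $T^1(B)=T^1(M^-)=0$. The six-term sequence for $M^-=\cM(\fB^\sat)/B$ then gives $T(M^-)=0$. Hence $T(M^+)\simeq T(\Br(M))$. The last assertion follows, since $\iota$ is injective for $\Br(M)$ and $\Ac\otimes M^+\subset\Ac\otimes M$.

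\medskip

iii) Let $Z'$ be the kernel of $P^{i-1}\to B$. The first map of (\ref{eq:surj}) is surjective and $T^1(P^{i-1})=0$, so $T^1(Z')=0$. The triple $H^{i-1}(\cC)$ is a quotient of $Z'$.

\medskip

iv) Proposition \ref{prop:ker} iii), which applies by Theorem \ref{th:model} iii), gives $Z=\cM(\fZ)$. Proposition \ref{prop:im} ii) gives $\fB=\fB^\sat$, hence $B=\cM(\fB^\sat)$ as triples. So $M=\cM(\fM)$ with $\fM=\fZ/\fB$. By the same proposition all the $p^j\fM$ are saturated, so the $p^j\fM/p^{j+1}\fM$ are free over $k[[u]]$. Choose a basis of $\fM/p\fM$ adapted to the kernels of the surjections onto these modules. A lifting of this basis exhibits $\fM$ as a direct sum of modules $\fS/p^j$.
\end{proof}

\section{Computation of the \'etale cohomology}
\label{sec:et}

\subsection{The theorem of Kato and Tsuji}

Let $\bar X_n$ be the base change of the log scheme $X$ to $\O_{\bar K}/p^n$. Its log-crystalline cohomology over $W_n$ is computed by $\cC_{\Acn}$, and its log-crystalline cohomology over $S_n$ by $\cC_{\Asn}$; see \cite[\S\S3--4]{Ka94} and \cite[\S3.1]{Br98}. Functoriality gives maps
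$$\rho:H^j(\Fil^t\cC_{\Acn})\longrightarrow H^j(\Fil^t\cC_{\Asn}).$$
They commute with $G_K$, $\iota$ and $\phi_t$, their image is killed by $N$, and $\epsilon\circ\rho$ is the identity.

Put $M^t=H^j(\Fil^t\cC)$. By (\ref{eq:bc}) and flatness (Lemma \ref{lem:ast}),
\begin{equation}
\label{eq:kunneth}
H^j(\Fil^t\cC_{\Acn})=\Ac\otimes_SM^t,\qquad
\bigoplus_tH^j(\Fil^t\cC_{\Asn})=R(\Asn)\otimes_{R(S_n)}\bigoplus_tM^t .
\end{equation}
In particular $H^j(\cC_{\Asn})=\As\otimes_SM^0$. On it, $G_K$ acts through the first factor and $N$ by the Leibniz rule.

The following result has no hypothesis on $e$. It is the comparison of syntomic with \'etale cohomology, inserted in the long exact sequence which defines syntomic cohomology.

\begin{theo}[Kato {\cite[\S5]{Ka94}}, Tsuji {\cite{Ts00}}; see also {\cite[\S5]{Ca08}}]
\label{th:KT}
For $0\leq i\leq r\leq p-2$ there is a canonical $G_K$-equivariant exact sequence
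\begin{multline*}
H^{i-1}(\Fil^r\cC_{\Acn})\xrightarrow{\phi_r-\iota}H^{i-1}(\cC_{\Acn})\longrightarrow H^i_\et(X_{\bar K},\Z/p^n\Z)(r)\\
\longrightarrow H^i(\Fil^r\cC_{\Acn})\xrightarrow{\phi_r-\iota}H^i(\cC_{\Acn}).
\end{multline*}
\end{theo}

\subsection{The proof}

Put $V=H^i_\et(X_{\bar K},\Z/p^n\Z)(r)$ and $M=H^i(\cC)$.

\begin{proof}[Proof of Theorem \ref{th:comp}]
By (\ref{eq:kunneth}), Theorem \ref{th:KT} gives an exact sequence
$$0\to T^1(H^{i-1}(\cC))\to V\to T(M)\to0 .$$
By Theorem \ref{th:br}, we obtain $V\simeq T(M)\simeq\iota(T(M))$.

Let $x\in T(M)$. By (\ref{eq:kunneth}), $\rho(x)=\sum a_j\otimes x_j$ with $a_j\in\Fil^{t_j}\Asn$ and $x_j\in M^{r-t_j}$. Moving powers of $z$ across the tensor product, we may assume $0\leq t_j\leq r$. Since $\iota\rho(x)=\phi_r\rho(x)$ is killed by $N$, it belongs to $\Tst(M)$. We get maps
$$V\xrightarrow{\ \iota\rho\ }\Tst(M)\xrightarrow{\ \epsilon\ }\iota(T(M)).$$
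The first is $G_K$-equivariant, the second is injective by Lemma \ref{lem:tstT}, and the composite is bijective. So both are bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:breuil}]
In view of Theorem \ref{th:br}, it remains to compare $\Tst(M)$ and $\Tst(\Br(M))$. Let $y=\iota\rho(x)$ be an element of $\Tst(M)$. We know that $\epsilon(y)\in\Ac\otimes M^+$. Lemma \ref{lem:ast} ii), applied to $M/M^+$, shows that $y\in\As\otimes M^+$.

The graded module $\bigoplus_t\iota^{-1}(M^+)$ is the kernel of the $R(S_n)$-linear map $\bigoplus_tM^t\to(M/M^+)[z^{\pm1}]$. Since $R(\Asn)$ is flat, we can write $\rho(x)=\sum a_j\otimes x_j$ as above with $\iota(x_j)\in M^+$. Then $E^{t_j}x_j\in M^r$ lies over $M^+$, and $\phi_{r-t_j}(x_j)=c^{-t_j}\phi_r(E^{t_j}x_j)$. So the image of $y$ in $\As\otimes\Br(M)$ belongs to $\Tst(\Br(M))$. We get maps
$$\Tst(M)\longrightarrow\Tst(\Br(M))\xrightarrow{\ \epsilon\ }\iota(T(\Br(M))).$$
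Again the first is equivariant and the second is injective. The composite is bijective by Theorem \ref{th:br} ii).
\end{proof}

\section{The degrees $i\geq p-1$}
\label{sec:sharp}

In this section $p$ is any prime. We put $q=p^n$ and $\Lambda=\Z/q\Z$, and we fix an embedding $\Q_p\subset\C$. We first build an algebraic stack whose crystalline cohomology is a sum of Tate objects in degrees $\leq p-1$, but whose \'etale cohomology is too small in degree $p-1$. We then compare it with classifying stacks, whose cohomology consists of the same Tate objects and has no such defect.

\subsection{Reminders and preliminaries}

\subsubsection*{Tate classes}

For a smooth scheme $\cZ$ over $\Z_p$, let $D^j(\cZ)$ be the system of the groups
$$D_t=H^j((\cZ_n/\Lambda)_\cris,\J^{[t]})=H^j(\cZ_n,\Omega^{\geq t}),$$
with the maps $\iota:D_t\to D_{t-1}$ and, for $t\leq p-1$, $\phi_t:D_t\to D_0$. As before $D_t=D_0$ for $t<0$, and $\phi_{t-1}\iota=p\phi_t$. The definition extends to smooth algebraic stacks by descent. The graded pieces of the filtration are then given by Hodge cohomology $H^*(\cZ_n,\wedge^t\LL)$, where $\LL$ is the cotangent complex \cite{To,ABM}.

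Systems of finite $\Lambda$-modules with $D_t=0$ for large $t$ form an abelian category whose objects have finite length. The Krull--Schmidt theorem therefore holds in it.

For $w\geq0$, the twist $D\{w\}$ has components $D_{t-w}$ and maps $\phi_{t-w}$. A finite $\Lambda$-module $V$ is viewed as the system with $D_0=V$, $D_1=D_2=\dots=0$ and $\phi_0=\mathrm{id}$. A system is \emph{split} if it is a direct sum of objects $\Lambda\{w\}$ and $\F_p\{w\}$. A \emph{Tate class of weight $w$} in $D$ is an element of $D_w$ which defines a morphism $\Lambda\{w\}\to D$. Tate classes are stable under products, pull-backs, and traces along finite \'etale maps. For $w\leq p-1$, the Tate classes of weight $w$ in $\bigoplus_{w'}V_{w'}\{w'\}$ are exactly the elements of $V_w$, because $1-p^{w'-w}$ is a unit for $w'>w$.

\subsubsection*{Classifying stacks}

If $\Gm$ acts on a smooth affine scheme $Y$, the Hodge cohomology of $[Y/\Gm]$ is computed by $(\Omega^\bullet_Y)^{\Gm}[\eta]$. The differential is $\eta$ times the contraction with the vector field of the action, and $\eta$ is the Chern class of the standard character \cite{To}.

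Write $B\mu_m=[\Gm/\Gm]$, with a coordinate $v$ of weight $-m$, and put $\kappa=\dlog v$. The differential sends $\kappa$ to $-m\eta$. The nerve of this presentation consists of tori, on which the $p$-th power map lifts Frobenius, and $\phi_1$ fixes the forms $\dlog$. So $\eta$ is a Tate class of weight $1$, and so is any multiple of $\kappa$ which is a cocycle. Likewise first Chern classes are Tate classes. We obtain
\begin{equation}
\label{eq:BG}
\begin{gathered}
D^{2a}(B\mu_q)=\Lambda\{a\},\qquad D^{2a+1}(B\mu_q)=\Lambda\{a+1\},\qquad D^a(B(\Z/q\Z))=\Lambda,\\
D^1(B\mu_p)=\F_p\{1\},\qquad D^1(B(\Z/p\Z))=\F_p .
\end{gathered}
\end{equation}

Now write $[\mathbb A^1/\mu_q]=[(\mathbb A^1\times\Gm)/\Gm]$, with coordinates $y,v$ of weights $1,-q$, and put $x=y^qv$. The invariant forms make up the exterior algebra over $\Lambda[x]$ on $\kappa$ and $y^{q-1}v\,dy$. The differential sends these to $0$ and $x\eta$. The Hodge cohomology of $[\mathbb A^1/\mu_q]$ over $\Lambda$ is therefore
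\begin{equation}
\label{eq:root}
\Lambda[x,\eta]/(x\eta)\otimes_\Lambda(\Lambda\oplus\Lambda\kappa),
\end{equation}
and $\kappa=\dlog x$ where $x$ is invertible.

\subsubsection*{Approximation by projective schemes}

We call a stack \emph{admissible} if it is smooth over $\Z_p$ and of the form $[F/\Gamma]$. Here $\Gamma$ is a finite flat group scheme, and $F$ is a flat projective scheme with equidimensional Cohen--Macaulay fibres and smooth generic fibre. Products of admissible stacks are admissible. The next lemma is a form of the Godeaux--Serre construction, close to those of \cite[\S2]{BMS} and \cite{ABM}.

\begin{lemma}
\label{lem:approx}
For $\cZ$ admissible and $i\geq0$, there is a smooth projective $X$ over $\Z_p$, of relative dimension $i+1$, with
$$D^i(X)\simeq\bigoplus_{a\geq0}D^{i-2a}(\cZ)\{a\},\qquad H^i(X_\C,\Lambda)\simeq\bigoplus_{a\geq0}H^{i-2a}(\cZ_\C,\Lambda).$$
\end{lemma}

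\begin{proof}
As in the references just given, choose a representation $V$ of $\Gamma$, of large rank, such that the non-free locus in $\PP(V)$ has codimension $>i+1$ in each fibre. Put $F'=F\times\PP(V)$, of relative dimension $d$, and $\cZ'=[F'/\Gamma]$. This is a projective bundle over $\cZ$, so its cohomology in degree $i$ is given by the two right-hand sides.

The quotient scheme $F'/\Gamma$ is projective, and the image of the free locus is a smooth open subscheme. Cut $F'/\Gamma$ by $d-i-1$ hypersurfaces of large degrees. By Bertini's theorem over $\F_p$ \cite{Po}, we can arrange at each step that the special fibre stays smooth on this open set and that the dimension of the complement drops. The result is a smooth projective $X$ of relative dimension $i+1$, contained in the free locus. It is a complete intersection in $\cZ'$.

The pull-back of $\wedge^t\LL_{\cZ'}$ to $F'_n$ is a bounded complex of vector bundles in degrees $\geq0$, and $F'_n$ is Cohen--Macaulay. By Serre vanishing and duality, its sufficiently negative twists have no cohomology in degrees $<d$. The same then holds on $\cZ'_n$. We choose the degrees large enough for all $t\leq i+1$.

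If $I$ is the ideal of $X$, then $\Omega^t_X$ is built from the complexes $\wedge^{t-l}\LL_{\cZ'}|_X\otimes(I/I^2)^{[l]}[l]$ for $0\leq l\leq t$, where $(I/I^2)^{[l]}$ is the $l$-th divided power module. Using the Koszul resolution of $\O_X$, we find that the cone of $R\Gamma(\cZ'_n,\wedge^t\LL)\to R\Gamma(X_n,\Omega^t)$ lies in degrees $\geq i+1-t$. Hence $D^i(\cZ')\simeq D^i(X)$.

Over $\C$, the complement of the preimage of $X$ in $F'_\C$ is smooth and is a union of $d-i-1$ affine open sets. Its cohomology with compact support vanishes in degrees $\leq i+1$. This gives the second isomorphism.
\end{proof}

We define the \emph{defect} of $\cZ$ in degree $j$ by
$$\delta^j(\cZ)=\operatorname{length}H^j_{\mathrm{dR}}(\cZ_n/\Lambda)-\operatorname{length}H^j(\cZ_\C,\Lambda).$$

\subsection{A quotient of the Fermat hypersurface}

We index the coordinates of $\PP^{p-1}$ by $\F_p$. The group $G=\Z/p\Z$ permutes them by translation, and $\Delta=\F_p^\times$ by multiplication. Over $\Z_p$, put
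$$F=\Big\{\sum_jy_j^q=0\Big\}\subset\PP^{p-1},\qquad\cY=[F/\mu_q^p],\qquad\cX=[\cY/G]=[F/(\mu_q^p\rtimes G)].$$
Let $\PP\subset\PP^{p-1}$ be the hyperplane $\sum x_j=0$, and let $f:\cY\to\PP$ be given by $x_j=y_j^q$.

At each point of $\PP$ at least two coordinates are non-zero, say $x_0$ and $x_1$. The open set $x_0x_1\neq0$ is open in the affine space with coordinates $x_j/x_0$, $j\geq2$. Over it, $y_1/y_0$ defines a $\mu_q$-torsor. Using the coordinates $\zeta_0$ and $\zeta_j/\zeta_0$ on $\mu_q^p$, we see that $\cY$ is there the restriction of
\begin{equation}
\label{eq:local}
B\mu_q\times[\mathbb A^1/\mu_q]^{p-2}.
\end{equation}
So $\cY$ and $\cX$ are smooth over $\Z_p$, although $F$ is not, and they are admissible. For $p=2$, the stack $\cX$ is a variant of the example of \cite[\S2.1]{BMS}.

\medskip

On $\cY$ we have the following Tate classes of weight $1$: the pull-backs $\kappa_j$ of $\kappa$ under the $p$ projections to $B\mu_q$, the Chern classes $\eta_j$ of the divisors $y_j=0$, and the Chern class $h$ of $\O(1)$. The last one comes from $\cX$.

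Let $L=\bigoplus\Lambda\kappa_j$ be the permutation module. On $\PP_n$, let $\cE$ be the quotient of $L\otimes\O$ by the line subbundle $\O(-1)$ spanned by $\sum x_j\kappa_j$. For $I\subset\F_p$, let $\PP_I\subset\PP_n$ be defined by $x_j=0$ for $j\in I$. It is empty unless $m=p-2-|I|\geq0$, and it is then a projective space of dimension $m$. Put $A_I=H^0(\PP_I,\bigwedge^\bullet\cE)$.

The restriction of $\cE$ to $\PP_I$ is $(\O^{m+1}/\O(-1))\oplus\O^{|I|+1}$. The Koszul resolution shows that its exterior powers have no higher cohomology, that $\bigwedge^\bullet L\to A_I$ is surjective, and that $A_I$ is free with Poincar\'e polynomial
\begin{equation}
\label{eq:poincare}
(1+\tau)^{|I|+1}\big((1+\tau)^{m+1}-\tau^{m+1}\big).
\end{equation}
For $A=A_\emptyset$ this gives $A^t=\bigwedge^tL$ if $t\leq p-2$. Since $\det\cE=\O(1)\otimes\det L$, we also have $A^{p-1}=(L/\Lambda)\otimes\det L$, where $\Lambda\subset L$ is the diagonal.

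\begin{lemma}
\label{lem:Y}
The Hodge cohomology of $\cY_n$ is
\begin{equation}
\label{eq:hodge}
\bigoplus_{a\geq0}\ \bigoplus_{\alpha\in\N^p}h^a\eta^\alpha A_{\operatorname{supp}\alpha}.
\end{equation}
For $j\leq p-1$, there is an isomorphism $D^j(\cY)\simeq\bigoplus_wH^{j-w}(\cY_n,\wedge^w\LL)\{w\}$ which is equivariant under $G\rtimes\Delta$.
\end{lemma}

\begin{proof}
By (\ref{eq:root}) and (\ref{eq:local}), the sheaf $R^0f_*\LL$ is locally free. Where all the $x_j$ are invertible we have $\kappa_j-\kappa_0=\dlog(x_j/x_0)$, so $\sum x_j\kappa_j=0$. This relation then holds everywhere. The same formulas show that $x_j\eta_j=0$. We get a map of sheaves of algebras
$$\textstyle\bigwedge^\bullet\cE\otimes\O[h,\eta_0,\dots,\eta_{p-1}]/(x_j\eta_j)_j\longrightarrow\bigoplus_{a,t}R^af_*\wedge^t\LL .$$
On the open set $x_0x_1\neq0$, the sections $\kappa_0$ and $\kappa_j-\kappa_0$ for $j\geq2$ form a basis of $\cE$. The classes $\kappa_0$ and $h$ generate the cohomology of the factor $B\mu_q$ in (\ref{eq:local}), while $\kappa_j-\kappa_0$ and $\eta_j$ are the generators (\ref{eq:root}) of the other factors. So the map is an isomorphism, by the K\"unneth formula.

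Its source is the direct sum of the sheaves $h^a\eta^\alpha\bigwedge^\bullet\cE|_{\PP_{\operatorname{supp}\alpha}}$, which have no higher cohomology. This proves (\ref{eq:hodge}).

Hodge cohomology is thus free, with a basis which lifts to Tate classes. These classes give a decomposition of $D^j(\cY)$ of the stated form. For $j\leq p-1$ its summand of weight $w$ is generated by all the Tate classes of weight $w$, so the decomposition is equivariant.
\end{proof}

\begin{prop}
\label{prop:X}
For $j\leq p-1$, the system $D^j(\cX)$ is split, with weights $\leq j$, and $\delta^j(\cX)\geq0$. Moreover $\delta^{p-1}(\cX)>0$.
\end{prop}

\begin{proof}
\emph{Degeneration.} We use the spectral sequence of systems
$$E_2^{a,b}=H^a(G,D^b(\cY))\Longrightarrow D^{a+b}(\cX).$$
The group $G$ acts freely on the non-empty proper subsets of $\F_p$. Hence the part of (\ref{eq:hodge}) with $\alpha\neq0$ is a free $\Lambda[G]$-module, and so is $A^t$ for $1\leq t\leq p-2$. In total degrees $\leq p-1$, the page $E_2$ therefore consists of three kinds of summands:
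\begin{enumerate}
\item[a)] the invariants of free $\Lambda[G]$-modules, in the column $a=0$;
\item[b)] the modules $H^a(G,\Lambda)h^{b/2}$ for $b$ even;
\item[c)] the module $(A^{p-1})^G\{p-1\}$ in $E_2^{0,p-1}$.
\end{enumerate}
They are all split. Indeed $H^a(G,\Lambda)=\F_p$ for $a>0$. The group $(A^{p-1})^G$ is $H^1(G,\Lambda)\otimes\det L$ if $p$ is odd, and is $\Lambda$ if $p=2$.

The summands a) have a basis of norms, which lift to traces of Tate classes. The summands b) lift by pull-back from $BG$ and multiplication by powers of $h$. In both cases the lifting is a morphism of systems to $D^*(\cX)$. The summand c) is generated by its component of index $t=p-1$. This component vanishes in the targets of the differentials, because $D^b(\cY)$ has weights $\leq p-2$ for $b\leq p-2$. Thus $E_\infty=E_2$ in total degrees $\leq p-1$.

\medskip

\emph{Splitting.} It remains to lift c) to $D^{p-1}(\cX)$ by a morphism of systems.

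Let $p$ be odd. The preimage of c) is an extension of c) by an object with graded pieces $H^{2l}(G,\Lambda)h^{(p-1)/2-l}$, for $1\leq l\leq(p-1)/2$. The group $\Delta$ acts on the spectral sequence. Let $\chi$ be the character, of order $p-1$, through which it acts on $H^1(G,\Lambda)$. It acts on these graded pieces by $\chi^l$. A generator of $\Delta$ is a $(p-1)$-cycle, so $\Delta$ acts on $\det L$ by $\chi^{(p-1)/2}$, and on c) by $\chi^{(p+1)/2}$. This differs from all the $\chi^l$ above. As $|\Delta|$ is prime to $p$, the extension splits.

Let $p=2$. Then $\cX=[U/(G\times\Gm)]$, where $U=\{x_0+x_1=0\}\subset\Gm^2$ and $\Gm$ acts with weight $q$. Embed the nerve of this action in the nerve of the action on $\Gm^2$, where squaring the coordinates lifts Frobenius. In the completed divided power envelope of $U$, put $\ell=\log(-x_1/x_0)\in\Fil^1$. It is invariant under $\Gm$. If $g$ generates $G$, then
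$$g^*\ell=-\ell,\qquad g^*\dlog x_0-\dlog x_0=d\ell,\qquad\phi(\ell)=\log(-1)+2\ell=2\ell .$$
So $\dlog x_0$, together with the $1$-cochain $g\mapsto\ell$, is a cocycle modulo $q$ fixed by $\phi_1$. It is a Tate class of weight $1$, and it restricts to a generator of $D^1(\cY)=D^1(B\mu_q)$.

\medskip

\emph{The defect.} By the degeneration, in degrees $\leq p-1$ the de Rham cohomology of $\cX_n$ has the same lengths as
\begin{equation}
\label{eq:count}
H^*(G,A)[h]\ \oplus\ \bigoplus_I\ \bigoplus_{\operatorname{supp}\alpha=I}\eta^\alpha A_I[h].
\end{equation}
Here $I$ runs through representatives of the $G$-orbits of non-empty subsets with $|I|\leq p-2$.

Stratify $\cX_\C$ according to the set of vanishing coordinates, and put $U_I=\{x\in\Gm^{\F_p\setminus I}:\sum x_j=0\}$ over $\C$. The open stratum is $[U/(G\times\Gm)]$ with $U=U_\emptyset$. The stratum attached to the orbit of $I\neq\emptyset$ is $[U_I/\Gm]\times B\mu_q^I$, which is smooth of codimension $|I|$.

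The variety $U_I$ is the product of $\Gm$ with the complement of $m+2$ hyperplanes in general position in $\PP^m$. By the theorem of Brieskorn and Orlik--Solomon \cite{OT}, its cohomology is free, with Poincar\'e polynomial $(1+\tau)((1+\tau)^{m+1}-\tau^{m+1})$. For $I=\emptyset$ it is the quotient of $\bigwedge^\bullet L$ by the ideal generated by $\sum(-1)^j\kappa_0\cdots\widehat{\kappa_j}\cdots\kappa_{p-1}$, so $H^*(U,\Lambda)\simeq A$ as a $G$-module.

The Gysin sequences bound the lengths of $H^*(\cX_\C,\Lambda)$ by the sum of the contributions of the strata. By the Leray spectral sequence over $B\Gm$, the contribution of $I\neq\emptyset$ is bounded coefficientwise by the series
$$\tau^{2|I|}\cdot\frac{(1+\tau)\big((1+\tau)^{m+1}-\tau^{m+1}\big)}{1-\tau^2}\cdot\Big(\frac{1+\tau}{1-\tau^2}\Big)^{|I|}.$$
By (\ref{eq:poincare}), this is the series of the corresponding term of (\ref{eq:count}). In the same way, the contribution of the open stratum is bounded by $H^*([U/G],\Lambda)[h]$. Finally $H^*([U/G],\Lambda)$ is bounded by $H^*(G,A)$, through the spectral sequence
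$$H^a(G,A^b)\Longrightarrow H^{a+b}([U/G],\Lambda).$$
This proves $\delta^j(\cX)\geq0$ for $j\leq p-1$.

In characteristic zero $G$ acts freely on $U$, since a fixed point would satisfy $px_0=0$. So $[U/G]$ is an affine variety of dimension $p-1$, and its $H^p$ vanishes. The non-zero term $H^p(G,A^0)$ must then be hit by a differential, whose source has total degree $p-1$. The last bound is therefore strict in degree $p-1$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $\mathcal K$ be the free abelian group on the isomorphism classes of indecomposable systems. By Krull--Schmidt, a system $D$ is determined up to isomorphism by its class $[D]\in\mathcal K$. Let $\mathbf w$ act on $\mathcal K\oplus\Z$ by the twist $\{1\}$ on $\mathcal K$ and by the identity on $\Z$. For $\cZ$ admissible, put
$$\Pi(\cZ)=\sum_j\big([D^j(\cZ)],\delta^j(\cZ)\big)\tau^j\in(\mathcal K\oplus\Z)[[\tau]].$$
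By (\ref{eq:BG}) and the K\"unneth formula, taking the product with $B\mu_q$, or with $B(\Z/q\Z)$, multiplies $\Pi(\cZ)$ by $1+\beta_1$, or by $1+\beta_0$, where
$$1+\beta_1=\frac{1+\mathbf w\tau}{1-\mathbf w\tau^2}=1+\mathbf w\tau+\cdots,\qquad1+\beta_0=\frac1{1-\tau}=1+\tau+\cdots.$$

Let $\mathcal G\subset\mathcal K\oplus\Z$ be the subgroup generated by the pairs $([D^i(X)],\delta^i(X))$, for $X$ smooth and projective of relative dimension $i+1$ over $\Z_p$. By Lemma \ref{lem:approx}, for all admissible $\cZ$ and all $a,b\geq0$, the group $\mathcal G$ contains the coefficient of $\tau^i$ in
$$(1-\mathbf w\tau^2)^{-1}\beta_1^a\beta_0^b\,\Pi(\cZ).$$
We use this three times.
\begin{itemize}
\item Take $\cZ=\operatorname{Spec}\Z_p$ and $a+b=i$. We get $([\Lambda\{w\}],0)\in\mathcal G$ for $0\leq w\leq i$.
\item Take $a+b=i-1$, and subtract the coefficient for $\operatorname{Spec}\Z_p$ from the one for $B\mu_p$ or $B(\Z/p\Z)$. We get $([\F_p\{w\}],0)\in\mathcal G$ for $0\leq w\leq i$.
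\item Take $\cZ=\cX$, $a=0$ and $b=i-p+1$. Only the terms of $\Pi(\cX)$ of degree $\leq p-1$ contribute. They do so with non-negative multiplicities, and the term of degree $p-1$ occurs once. By Proposition \ref{prop:X} we get $([D],\delta)\in\mathcal G$, with $D$ split of weights $\leq i$ and $\delta>0$.
\end{itemize}
It follows that $(0,\delta)\in\mathcal G$. Taking disjoint unions, we find smooth projective schemes $X$ and $X'$ with $D^i(X)\simeq D^i(X')$ and $\delta^i(X)-\delta^i(X')=\delta$. Their de Rham cohomology groups in degree $i$ have the same length, so their Betti cohomology groups do not. This is ii).

For i), we form the complex $\cC$ of \S\ref{subsec:dR} for $X_{\O_K}$ from liftings and Frobenius maps defined over $\Z_p$. Since $R(S_n)$ is free over $\Lambda[z]$, we obtain
$$\bigoplus_tH^i\big(((X_{\O_K})_n/S_n)_\cris,\J^{[t]}\big)=R(S_n)\otimes_{\Lambda[z]}\bigoplus_tD^i(X)_t ,$$
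with $\phi_{a+t}=\phi_a\otimes\phi_t$ and $N=N\otimes1$. The same holds for $X'$. The log-crystalline cohomology, with all its structures, thus depends only on the system $D^i(X)\simeq D^i(X')$.
\end{proof}

\begin{thebibliography}{BMS18}

\bibitem[ABM21]{ABM} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[Br98]{Br98} C.~Breuil, \emph{Cohomologie \'etale de $p$-torsion et cohomologie cristalline en r\'eduction semi-stable}, Duke Math. J. \textbf{95} (1998).

\bibitem[Br02]{Br02} C.~Breuil, \emph{Integral $p$-adic Hodge theory}, in Algebraic Geometry 2000, Azumino, Adv. Stud. Pure Math. \textbf{36} (2002).

\bibitem[Ca08]{Ca08} X.~Caruso, \emph{Conjecture de l'inertie mod\'er\'ee de Serre}, Invent. Math. \textbf{171} (2008). Numbering as in arXiv:math/0509685.

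\bibitem[Ca11]{Ca11} X.~Caruso, \emph{$\F_p$-repr\'esentations semi-stables}, Ann. Inst. Fourier \textbf{61} (2011); arXiv:0811.2340.

\bibitem[CL09]{CL} X.~Caruso and T.~Liu, \emph{Quasi-semi-stable representations}, Bull. Soc. Math. France \textbf{137} (2009); arXiv:0709.2118.

\bibitem[DW]{DW} N.~Diaz-Wahl, \emph{Semistable $\Z_p$-local systems and relative Breuil modules}, arXiv:2612.49543.

\bibitem[Fa99]{Fa99} G.~Faltings, \emph{Integral crystalline cohomology over very ramified valuation rings}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[FM87]{FM} J.-M.~Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. \textbf{67} (1987).

\bibitem[Ka89]{Ka89} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Ka94]{Ka94} K.~Kato, \emph{Semi-stable reduction and $p$-adic \'etale cohomology}, Ast\'erisque \textbf{223} (1994).

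\bibitem[LL20]{LL1} S.~Li and T.~Liu, \emph{Comparison of prismatic cohomology and derived de Rham cohomology}, arXiv:2012.14064.

\bibitem[LL22]{LL2} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, arXiv:2204.03411.

\bibitem[OT92]{OT} P.~Orlik and H.~Terao, \emph{Arrangements of hyperplanes}, Grundlehren Math. Wiss. \textbf{300}, Springer, 1992.

\bibitem[Po04]{Po} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

\bibitem[TVX24]{TVX} G.~Terentiuk, V.~Vologodsky and Y.~Xu, \emph{Prismatic $F$-gauges and Fontaine--Laffaille modules}, arXiv:2402.17755.

\bibitem[To18]{To} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018).

\bibitem[Ts00]{Ts00} T.~Tsuji, \emph{On $p$-adic nearby cycles of log smooth families}, Bull. Soc. Math. France \textbf{128} (2000).

\end{thebibliography}

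\end{document}
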